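\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{remark}[defi]{Remark}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\e}{{\mathrm{e}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{The density of sets avoiding distance $1$ in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the measurable sets avoiding distance $1$ in an $n$-dimensional normed space have density exponentially small in $n$, unless the unit ball can be approximated in volume by a polyhedron with subexponentially many facets. In particular, the exponential bound of Frankl and Wilson for Euclidean space extends to all finite-dimensional subspaces of any uniformly convex Banach space, and more generally of any space of nontrivial type or of cotype $2$. The proof combines a gradient estimate for the minimizer of a nonlinear energy with a positivity argument along arithmetic progressions. It requires neither symmetry nor finite configurations of points, and it also applies to hypersurfaces that are not convex.
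\end{abstract}

\maketitle

\section{Introduction}

Let $X=(\R^n,\|\cdot\|)$ be a normed space with unit ball $K$. A set $S\subset\R^n$ \emph{avoids $1$} when no two of its points satisfy $\|x-y\|=1$. We write $m_1(X)$ for the supremum of the upper density
\begin{equation*}
\limsup_{R\to\infty}\frac{\vol(S\cap[-R,R]^n)}{(2R)^n}
\end{equation*}
over the measurable sets $S$ with this property. The open balls of radius $1/2$ around the points of a maximal $2$-separated set show that $m_1(X)\geq 4^{-n}$. The \emph{measurable chromatic number} $\chi_m(X)$, the least number of measurable sets avoiding $1$ that cover $X$, satisfies
\begin{equation}\label{chi}
\chi_m(X)\geq \frac1{m_1(X)}.
\end{equation}

For the Euclidean norm, the study of $m_1$ goes back to Larman and Rogers \cite{LR}, who bounded it by the independence ratio of any finite unit distance graph. Frankl and Wilson \cite{FW} found graphs for which this ratio is exponentially small, and Raigorodskii \cite{Rai} improved their construction. Oliveira and Vallentin \cite{OV} obtained exponential decay in a second way, from the Fourier transform of the sphere. Bachoc, Passuello and Thiery \cite{BPT} merged the two methods and proved the bound $(1.268+o(1))^{-n}$. Recently Davies \cite{Dav} reached $(2+o(1))^{-n}$, by a Fourier argument that exploits the gap left around $1$ by the distances of a compact avoiding set.

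These proofs rest on the arithmetic of a quadratic form or on Bessel functions. They leave open whether exponential decay comes from this special structure or is a general feature of high dimension. The graphs of Frankl and Wilson can be drawn in $\ell_p^n$, and $m_1(X)=2^{-n}$ is known for some unit balls that tile space, as predicted by a conjecture of Bachoc and Robins (see \cite{BBMP}). For a typical norm, however, finite configurations are of little use: Alon, Buci\'c and Davies \cite{ABD} have shown that the ordinary chromatic number is then only linear in $n$. We know of no published exponential bound that holds even for all the norms close to the Euclidean one.

\smallskip

\noindent{\bf Notations:} The dual norm is $\|\cdot\|_*$ and its unit ball is $K^\circ$. To a finite set $\Theta\subset K^\circ$ we associate the polyhedron
\begin{equation*}
P_\Theta=\{x\in\R^n\ :\ |\theta(x)|\leq 1\text{ for all }\theta\in\Theta\}\supset K .
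\end{equation*}
Probability and expectation are denoted $\PP$ and $\E$.

\smallskip

We prove that exponential decay holds as soon as $K$ is far from all the polyhedra with few facets.

\begin{theorem}\label{Theorem 1}
There is an absolute constant $c>0$ with the following property. Let $0<\epsilon\leq 1/3$, and assume that
\begin{equation}\label{round}
\vol(P_\Theta\cap\epsilon^{-1}K)\geq 3^n\vol(K)
\end{equation}
for every $\Theta\subset K^\circ$ with $|\Theta|\leq \e^{\epsilon n}$. Then
\begin{equation*}
m_1(X)\leq \e^{-c\epsilon^8n}.
\end{equation*}
\end{theorem}

Recall that a Banach space has \emph{type $p$} with constant $\tau$ if $\E\|\sum\pm x_i\|^p\leq \tau^p\sum\|x_i\|^p$ for all finite families of vectors, the signs being independent and uniform. It has \emph{nontrivial type} if this holds for some $p>1$, which is the case for every uniformly convex or uniformly smooth space. It has \emph{cotype $2$} if $\sum\|x_i\|^2\leq \tau^2\,\E\|\sum\pm x_i\|^2$ for some $\tau$.

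\begin{theorem}\label{Theorem 2}
Let $E$ be a Banach space of nontrivial type or of cotype $2$. There is a constant $c(E)>0$ such that every subspace $X\subset E$ of finite dimension $n$ satisfies
\begin{equation*}
4^{-n}\leq m_1(X)\leq \e^{-c(E)n}\qquad\text{and}\qquad \chi_m(X)\geq\e^{c(E)n}.
\end{equation*}
\end{theorem}

This determines the order of $\log m_1(X)$ for all the subspaces of $L_p$ and of the Schatten class $S_p$, for $1\leq p<\infty$. The result cannot be reduced to the Euclidean case by passing to a section, since for fixed $p>2$ the nearly Euclidean subspaces of $\ell_p^n$ have dimension $O(n^{2/p})$ (see \cite{FLM}). It has two limitations. Our constants are small, so we do not improve on \cite{Dav} for the Euclidean norm itself. Moreover, we do not settle the case of an arbitrary norm (see Remark \ref{rem-lim}).

The idea of the proof is to trade the hard constraint for a penalty. We replace the characteristic function of an avoiding set by the minimizer of an energy in which pairs at distance $1$ have an exponentially large, but finite, cost. A sharp edge in this minimizer could only be sustained by pairs whose difference lies in a cap of the unit sphere. When all caps are exponentially small, the minimizer is therefore regular, and it nearly avoids a whole interval of distances around $1$, whose length does not depend on $n$. Avoiding an interval is then seen to be exponentially costly by an elementary argument.

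\smallskip

Section \ref{section-bound} carries out this plan and leads to a general upper bound, which depends on the choice of a random vector. In section \ref{section-theorem 1} we construct a suitable random vector and obtain Theorem \ref{Theorem 1}. Section \ref{section-classes} treats the classical families of spaces and contains the proof of Theorem \ref{Theorem 2}. Section \ref{section-star} is concerned with hypersurfaces that are not convex, and we end with a list of open problems.

\section{A variational upper bound for $m_1$}\label{section-bound}

The convexity of the forbidden hypersurface plays no role in this section, so we work in a slightly wider setting. A \emph{gauge} is a continuous function $N:\R^n\to[0,\infty)$ that vanishes only at $0$ and satisfies $N(tx)=|t|N(x)$ for $t\in\R$. We define $m_1(N)$ as above, for the sets containing no pair with $N(x-y)=1$. Until section \ref{section-star}, the reader may take $N=\|\cdot\|$. An avoiding set is disjoint from one of its translates, so we always have
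\begin{equation}\label{half}
m_1(N)\leq 1/2.
\end{equation}

We say that a random vector $W$ in $\R^n$ is \emph{positive definite} if $\E\,\e^{i\xi\cdot W}\geq0$ for all $\xi\in\R^n$. Such a vector is symmetric. The difference of two independent copies of any random vector is positive definite, and this property is preserved by dilations, mixtures and independent sums.

\begin{theorem}\label{theorem-general}
Let $0<q\leq1/10$ and $0<k\leq n$. Let $N$ be a gauge such that
\begin{equation*}
|N(x)-N(y)|\leq\|x-y\|\quad\text{and}\quad N(x)\geq q\|x\|\qquad(x,y\in\R^n).
\end{equation*}
Assume that there is a positive definite random vector $W$ with $\|W\|\leq1$ and
\begin{equation}\label{caps}
\PP\big(|\theta(W)|>N(W)-6q\big)\leq\e^{-k}\qquad\text{for all }\theta\in K^\circ .
\end{equation}
Then
\begin{equation*}
m_1(N)\leq\exp\Big(-\frac{q^6k^2}{1500\,n}\Big).
\end{equation*}
\end{theorem}

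Let us comment on the hypothesis when $N=\|\cdot\|$. Each value of $W$ is normed by some functional; \eqref{caps} asks that no fixed functional comes close to norming $W$, except with probability $\e^{-k}$. The choice $\theta=0$ shows that $W$ is rarely short. No regularity is required of the norm or of the law of $W$. In all our applications, $k$ is proportional to $n$.

If $q^2k<2$, the theorem follows from \eqref{half}. So we assume until the end of this section that $q^2k\geq2$; in particular $k\geq200$. We set
\begin{equation*}
r=qk\in[1,n],\qquad \lambda=\e^{4r},\qquad \Lambda=\frac{710\,n}{q^2k}.
\end{equation*}
The proof is prepared by three lemmas.

\subsection{A measure on the unit sphere}
Let $\beta=12n/q$, and let $Z$ and $Z'$ have density proportional to $\e^{-\beta\|z\|}$, with $W$, $Z$, $Z'$ independent. We define
\begin{equation*}
V=W+Z-Z',\qquad v=V/N(V),\qquad \sigma=1+\beta N(V).
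\end{equation*}
The vector $V$ is positive definite and has a density. The vector $v$ is symmetric, with $N(v)=1$ and $\|v\|\leq1/q$.

\begin{lemma}\label{lemma-measure}
The following hold.
\begin{enumerate}
\item[(i)] $\PP\big(|\theta(v)|>(1-3q)\|\theta\|_*\big)\leq3\e^{-k}$ for every linear form $\theta$.
\item[(ii)] $\PP\big(N(V)<5q\text{ or }\|V\|>2\big)\leq3\e^{-k}$.
\item[(iii)] $(\E\,\sigma^r)^{1/r}\leq13n/q$.
\item[(iv)] Every smooth function $H\geq0$ on $\R^n$ satisfies
\begin{equation*}
\big\|\E\, dH(v)\big\|_*\leq\E\big(|\langle dH(v),v\rangle|+\sigma H(v)\big).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $\beta\|Z\|$ has the Gamma law of parameter $n$, whose $n$-th moment is $n(n+1)\cdots(2n-1)\leq(2n)^n$. Hence
\begin{equation}\label{noise}
(\E\|Z\|^n)^{1/n}\leq q/6\qquad\text{and}\qquad\PP(\|Z\|>q/2)\leq3^{-n}\leq\e^{-k}.
\end{equation}
Let $\theta\in K^\circ$. By \eqref{caps} and \eqref{noise}, outside an event of probability at most $3\e^{-k}$ we have $\|V-W\|\leq q$ and $|\theta(W)|\leq N(W)-6q$. Then
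\begin{equation*}
5q\leq N(V)\leq\|V\|\leq1+q\qquad\text{and}\qquad|\theta(V)|\leq N(V)-4q,
\end{equation*}
so that $|\theta(v)|\leq1-4q/(1+q)\leq1-3q$. This proves (i) and (ii). Since $r\leq n$, \eqref{noise} also gives $(\E\,\sigma^r)^{1/r}\leq1+\beta(1+q/3)\leq13n/q$, which is (iii).

For (iv), consider $\Psi(z)=N(z)H(z/N(z))$, with $\Psi(0)=0$. This function is nonnegative and Lipschitz. Let $\|w\|\leq1$. Almost surely $N$ has a differential $\nu$ at $V$, with $\|\nu\|_*\leq1$, and then
\begin{equation*}
\partial_w\Psi(V)=\nu(w)H(v)+\langle dH(v),w-\nu(w)v\rangle .
\end{equation*}
Therefore
\begin{equation*}
|\E\langle dH(v),w\rangle|\leq|\E\,\partial_w\Psi(V)|+\E\big(|\langle dH(v),v\rangle|+H(v)\big).
\end{equation*}
The logarithm of the density of $Z$ is $\beta$-Lipschitz, so an integration by parts in $Z$ gives $|\E\,\partial_w\Psi(V)|\leq\beta\,\E\,\Psi(V)=\E\big(\beta N(V)H(v)\big)$.
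\end{proof}

The point of (iv) is that only the \emph{radial} derivative of $H$ appears on the right.

\subsection{The energy and its minimizer}
As in \cite{OV}, \cite{BPT} and \cite{Dav}, it is enough to consider closed periodic sets. Indeed, given an avoiding set, we may take a compact subset of its intersection with a large cube, of nearly the same volume, and repeat it periodically with margins of fixed width. So let $A$ be a compact subset of a torus $\T=\R^n/\ell\Z^n$ whose lift to $\R^n$ is avoiding. Integrals over $\T$ are taken for the Haar probability measure, and $\delta$ denotes the measure of $A$.

The lift of $A-A$ is closed and misses the compact set $\{N=1\}$, so these two sets are at positive distance. Let $Y$ be a symmetric random vector with a smooth density, independent of $V$, such that $\|Y\|$ is always less than this distance and less than $q/\Lambda$. The operator
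\begin{equation*}
TF(x)=\E\,F(x+v+Y)
\end{equation*}
is the convolution on $\T$ with a smooth, even, nonnegative kernel. It is compact and self-adjoint on $L^2(\T)$, and $\int\mathbf 1_A\,T\mathbf 1_A=0$.

\begin{lemma}\label{lemma-minimizer}
There is a smooth function $F:\T\to(0,1]$ such that
\begin{equation}\label{EL}
F^{q-1}-F=\lambda\,TF\qquad\text{and}\qquad\int F^q\geq\delta .
\end{equation}
\end{lemma}

\begin{proof}
On the cone of nonnegative functions in $L^2(\T)$, we minimize
\begin{equation*}
J(F)=\frac\lambda2\int F\,TF+\int\Big(\frac{F^2}2-\frac{F^q}q\Big).
\end{equation*}
The first term is nonnegative, and weakly continuous on bounded sets. The second one is convex, continuous, and tends to infinity with $\|F\|_2$. So a minimizer $F$ exists.

For each $x$, the strictly convex function $h_x(t)=\lambda t\,TF(x)+t^2/2-t^q/q$ attains its minimum over $t\geq0$ at the solution $t=F_1(x)$ of
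\begin{equation*}
t^{q-1}-t=\lambda\,TF(x).
\end{equation*}
The left side is a decreasing diffeomorphism from $(0,\infty)$ onto $\R$ vanishing at $1$, and $TF$ is smooth and nonnegative. Thus $F_1$ is smooth, with values in $(0,1]$. By convexity, for $0<s<1$,
\begin{equation*}
0\leq J\big(F+s(F_1-F)\big)-J(F)\leq s\int\big(h_x(F_1(x))-h_x(F(x))\big)dx+O(s^2).
\end{equation*}
Letting $s\to0$, we find that $F=F_1$ almost everywhere, which proves the equation in \eqref{EL}. Multiplying it by $F$ and integrating, we get $J(F)=-(\frac1q-\frac12)\int F^q$. Since $J(F)\leq J(\mathbf 1_A)=-(\frac1q-\frac12)\delta$, the inequality in \eqref{EL} follows.
\end{proof}

From now on we write $\rho=F^q$. By \eqref{EL},
\begin{equation}\label{marginal}
F\leq\rho\leq1\qquad\text{and}\qquad\lambda F\,TF\leq\rho .
\end{equation}
The smoothness of $F$ comes from $Y$, and so it depends a priori on the set $A$. The next lemma, which is the heart of the matter, gives a bound that does not.

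\begin{lemma}\label{lemma-gradient}
The function $g=\rho^{1/r}$ satisfies $\big(\int\|dg\|_*^r\big)^{1/r}\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $u=dF/F$ and $U=\big(\int\rho\,\|u\|_*^r\big)^{1/r}$, which is finite. We will bound $U$ by a smaller multiple of itself, plus a constant.

\smallskip
\noindent{\sl First step.} Differentiating \eqref{EL}, we obtain
\begin{equation*}
-\big((1-q)F^{q-1}+F\big)u=\lambda\,d(TF).
\end{equation*}
For $x\in\T$, put $y=x+v+Y$ and $\omega=\lambda F(x)F(y)$. We multiply the last equation by $F(x)$, and we apply Lemma \ref{lemma-measure} (iv), conditionally on $Y$, to $H=F(x+Y+\cdot)$. This gives
\begin{equation*}
(1-q)\rho(x)\|u(x)\|_*\leq\E\Big(\omega\big(|\langle u(y),v\rangle|+\sigma\big)\Big).
\end{equation*}
By \eqref{marginal}, $\E\,\omega\leq\rho(x)$. So H\"older's inequality yields
\begin{equation*}
(1-q)^r\rho(x)\|u(x)\|_*^r\leq\E\Big(\omega\big(|\langle u(y),v\rangle|+\sigma\big)^r\Big).
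\end{equation*}
We integrate over $x$ and use Minkowski's inequality, together with $\omega\leq\lambda$ and Lemma \ref{lemma-measure} (iii). Since $13\lambda^{1/r}=13\e^4\leq710$, we get
\begin{equation}\label{U1}
(1-q)U\leq I^{1/r}+\frac{710\,n}q,\qquad\text{where }I=\int\E\big(\omega\,|\langle u(y),v\rangle|^r\big)dx .
\end{equation}

\smallskip
\noindent{\sl Second step.} In $I$, we take $y$ as the variable of integration:
\begin{equation*}
I=\int\lambda F(y)\,\E\Big(F(y-v-Y)\,|\langle u(y),v\rangle|^r\Big)dy .
\end{equation*}
Inside the expectation, $u(y)$ is now a fixed linear form. Consider first the event $|\langle u(y),v\rangle|\leq(1-3q)\|u(y)\|_*$. Because $v+Y$ is symmetric, $\E\,F(y-v-Y)=TF(y)$. So, by \eqref{marginal}, this event contributes at most $(1-3q)^rU^r$ to $I$.

The complementary event has probability at most $3\e^{-k}$, by Lemma \ref{lemma-measure} (i). On it we use the bounds $F(y-v-Y)\leq1$, $F(y)\leq\rho(y)$ and $\|v\|\leq1/q$, and we find a contribution of at most $3\e^{-k}\lambda q^{-r}U^r$. This is at most $q^rU^r$, because
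\begin{equation*}
\ln3+4r+2r\ln(1/q)=\ln3+kq\big(4+2\ln(1/q)\big)\leq\ln3+0.87k\leq k .
\end{equation*}
Hence $I^{1/r}\leq(1-3q)U+qU=(1-2q)U$.

\smallskip
\noindent{\sl Conclusion.} With \eqref{U1}, we obtain $qU\leq710n/q$. Since $dg=(q/r)\,g\,u$, we have $\big(\int\|dg\|_*^r\big)^{1/r}=qU/r\leq\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-general}]
For $z\in\R^n$, let
\begin{equation*}
f(z)=\int\rho(x)\rho(x+z)\,dx\in[0,1],\qquad\Phi(z)=f(z)^{1/r}=\|g\,g(\cdot+z)\|_{L^r(\T)} .
\end{equation*}
Since $g\leq1$, Lemma \ref{lemma-gradient} shows that
\begin{equation}\label{Lip}
|\Phi(z)-\Phi(z')|\leq\|g(\cdot+z)-g(\cdot+z')\|_{L^r(\T)}\leq\Lambda\|z-z'\| .
\end{equation}
On the other hand, $\Phi$ is small on average near the unit sphere. Indeed, Jensen's inequality and \eqref{marginal} give $\E\,f(v+Y)\leq\big(\int F\,TF\big)^q\leq\lambda^{-q}$, that is,
\begin{equation}\label{small}
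\big(\E\,\Phi(v+Y)^r\big)^{1/r}\leq\e^{-4q}\leq1-3q .
\end{equation}

Let $a=q/(2\Lambda)$ and $m=\lceil1/(5qa)\rceil\leq\Lambda/(2q^2)$. We estimate in two ways the quantity
\begin{equation*}
\Pi=\E\prod_{j=1}^mf(jaV).
\end{equation*}
The function $f$ has the absolutely convergent expansion $f(z)=\sum_\xi|\widehat\rho(\xi)|^2\e^{i\xi\cdot z}$. We expand the product accordingly. As $V$ is positive definite, every term has a nonnegative expectation. Keeping only the term in which all the frequencies vanish, we find
\begin{equation}\label{lower}
\Pi\geq\Big(\int\rho\Big)^{2m}\geq\delta^{2m}.
\end{equation}

Now suppose that $N(V)\geq5q$ and $\|V\|\leq2$. The index $j=\lceil1/(aN(V))\rceil$ lies between $1$ and $m$, and $\|jaV-v\|\leq a\|V\|\leq q/\Lambda$. Since $\|Y\|\leq q/\Lambda$, \eqref{Lip} gives $f(jaV)\leq(\Phi(v+Y)+2q)^r$, while the other factors are at most $1$. By Lemma \ref{lemma-measure} (ii), Minkowski's inequality and \eqref{small},
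\begin{equation}\label{upper}
\Pi\leq(1-q)^r+3\e^{-k}\leq2\e^{-q^2k}\leq\e^{-q^2k/2}.
\end{equation}
From \eqref{lower} and \eqref{upper},
\begin{equation*}
\delta\leq\exp\Big(-\frac{q^2k}{4m}\Big)\leq\exp\Big(-\frac{q^4k}{2\Lambda}\Big)=\exp\Big(-\frac{q^6k^2}{1420\,n}\Big).\qedhere
\end{equation*}
\end{proof}

\section{The proof of Theorem \ref{Theorem 1}}\label{section-theorem 1}

We now derive from \eqref{round} a random vector that satisfies \eqref{caps}. Each set $\Theta$ provides a vector that is suitable for the functionals in $\Theta$, and the minimax theorem will produce a mixture that is suitable for all functionals at once. In view of \eqref{half}, we may assume that $\epsilon^8n$ exceeds a large absolute constant; in particular $n$ is large and $\epsilon\geq n^{-1/8}$.

We fix a finite $(\epsilon/20)$-net $\mathcal D$ of $K^\circ$ for the dual norm, and we call \emph{admissible} the subsets of $\mathcal D$ with at most $\e^{\epsilon n}$ elements. Let $\eta=\e^{-\epsilon n/2}$.

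\begin{lemma}\label{lemma-sample}
For every probability measure $\mu$ on $\mathcal D$, there is an admissible set $\Theta$ such that
\begin{equation*}
\mu\{\theta\ :\ |\theta(x)|>2.2\}\leq\eta\qquad\text{for all }x\in2(P_\Theta\cap\epsilon^{-1}K).
\end{equation*}
\end{lemma}

\begin{proof}
Take a $(1/10)$-net of $2\epsilon^{-1}K$ with at most $(1+40/\epsilon)^n$ points. Call one of its points $z$ \emph{heavy} if $\mu\{\theta:|\theta(z)|>2.1\}>\eta$. Let $\Theta$ consist of $M=\lfloor\e^{\epsilon n}\rfloor$ independent samples from $\mu$. The probability that some heavy point lies in $2.1P_\Theta$ is at most $(1+40/\epsilon)^n\e^{-\eta M}$. This is less than $1$, because $\eta M\geq\frac12\exp(n^{7/8}/2)$. So we can choose $\Theta$ such that no heavy point lies in $2.1P_\Theta$.

Let $x\in2\epsilon^{-1}K$ satisfy $\mu\{\theta:|\theta(x)|>2.2\}>\eta$. A point $z$ of the net with $\|x-z\|\leq1/10$ is heavy. Hence $|\theta(z)|>2.1$ for some $\theta\in\Theta$, and $x\notin2P_\Theta$.
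\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 1}]
For an admissible $\Theta$, let $D_\Theta$ be the difference of two independent uniform points of $P_\Theta\cap\epsilon^{-1}K$. Conditioning on one of the two points and using \eqref{round}, we see that
\begin{equation}\label{long}
\PP(\|D_\Theta\|\leq2.8)\leq(2.8/3)^n\leq\e^{-n/15}.
\end{equation}

Consider the finite matrix with entries $\PP(|\theta(D_\Theta)|>2.2)$, indexed by $\theta\in\mathcal D$ and by the admissible sets $\Theta$. By Lemma \ref{lemma-sample}, for every probability measure on $\mathcal D$ there is a $\Theta$ for which the average entry is at most $\eta$. By von Neumann's minimax theorem, some mixture $D$ of the vectors $D_\Theta$ satisfies $\PP(|\theta(D)|>2.2)\leq\eta$ for all $\theta\in\mathcal D$. Since $\|D\|\leq2/\epsilon$, it follows that
\begin{equation*}
\PP(|\theta(D)|>2.3)\leq\eta\qquad\text{for all }\theta\in K^\circ .
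\end{equation*}
The vector $D$ is positive definite and also satisfies \eqref{long}. Let $W=\epsilon D/2$. Then $\|W\|\leq1$ and, for all $\theta\in K^\circ$,
\begin{equation*}
\PP\big(|\theta(W)|>\|W\|-\epsilon/4\big)\leq\e^{-\epsilon n/2}+\e^{-n/15}\leq\e^{-\epsilon n/10}.
\end{equation*}
It remains to apply Theorem \ref{theorem-general} with $N=\|\cdot\|$, $q=\epsilon/24$ and $k=\epsilon n/10$.
\end{proof}

\begin{remark}\label{rem-lim}
If $K=P_\Theta$, then every vector $w$ satisfies $|\theta(w)|=\|w\|$ for some $\theta\in\Theta$, so \eqref{caps} with $N=\|\cdot\|$ forces $\e^k\leq|\Theta|$. Thus polytopes with few facets are beyond the reach of this argument, although the cube has $m_1=2^{-n}$. The obstacle is that a single flat facet is avoided by a union of parallel slabs of density $1/2$. A qualitative distinction between polytopes and other bodies already appears in the work of Kolountzakis \cite{Kol} on large distances in sets of positive density.
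\end{remark}

\section{Classical families of normed spaces}\label{section-classes}

\subsection{Uniformly convex spaces}
In this case no minimax argument is needed, and the bound is explicit in terms of one value of the modulus of convexity.

\begin{proposition}\label{prop-convex}
Let $0<\kappa\leq1$. Assume that $\|x+y\|\leq2(1-\kappa)$ for all unit vectors $x,y$ with $\|x-y\|\geq1/16$. Then
\begin{equation*}
m_1(X)\leq\exp\big(-(\kappa/96)^6\,n/1500\big).
\end{equation*}
\end{proposition}

\begin{proof}
By \eqref{half}, we may assume that $n\geq8$. Let $q=\kappa/96$, and let $2W$ be the difference of two independent uniform points of $K$. Given $\theta\in K^\circ$, choose a unit vector $x$ with $\theta(x)=\|\theta\|_*$.

Let $w\in K$ satisfy $\theta(w)>\|w\|-6q$ and $\|w\|\geq1/16$. For $y=w/\|w\|$ we have $\theta(x)\geq\theta(y)>1-\kappa$, hence $\|x+y\|>2(1-\kappa)$ and $\|x-y\|<1/16$. It follows that every $w\in K$ with $|\theta(w)|>\|w\|-6q$ lies within $1/16$ of the segment $[-x,x]$. These points are covered by $16$ translates of $K/8$, and $W$ falls in a given translate with probability at most $4^{-n}$. As $16\cdot4^{-n}\leq\e^{-n}$, Theorem \ref{theorem-general} applies with $k=n$.
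\end{proof}

\subsection{Type and volume ratio}
We will use Maurey's lemma (see \cite{Pis81}): in a space of type $p$ with constant $\tau$, each point in the convex hull of a subset of the unit ball lies within $2\tau m^{1/p-1}$ of an average of $m$ points of this subset, repetitions being allowed. The covering estimate in the next proof is of the kind established by Carl \cite{Car}. We include a short derivation, in the spirit of \cite{AMST}.

\begin{proposition}\label{prop-type}
For all $p>1$ and $\tau,b\geq1$, there is a constant $c>0$ with the following property. Let $L\subset K$ be the unit ball of a norm on $\R^n$ such that this norm and its dual have type $p$ with constant $\tau$, and assume that $\vol(K)\leq b^n\vol(L)$. Then $m_1(X)\leq\e^{-cn}$.
\end{proposition}

\begin{proof}
Let $t=1/(4b)$, let $m$ be an integer with $2\tau m^{1/p-1}\leq t/3$, and let $\epsilon=\min(t,1/(8m^2))$. By \eqref{half} we may assume that $n\geq1/\epsilon$. We verify \eqref{round} for a set $\Theta\subset K^\circ\subset L^\circ$ with $M$ elements, where $1\leq M\leq\e^{\epsilon n}$.

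Let $Q=\conv(\Theta\cup-\Theta)$. By Maurey's lemma in the dual space, there are at most $(2M)^m$ forms $\varphi$ such that the sets $\varphi+\frac t3L^\circ$ cover $Q$. For each of them, choose a point $x_\varphi$ at which $\varphi$ attains its maximum on $L$, and let $C$ be the convex hull of these points. If $\theta\in\varphi+\frac t3L^\circ$ and $x\in L$, then $\theta(x-x_\varphi)\leq2t/3$. So, by the minimax theorem, every $x\in L$ satisfies
\begin{equation*}
\min_{z\in C}\max_{\theta\in Q}\theta(x-z)=\max_{\theta\in Q}\min_{z\in C}\theta(x-z)\leq2t/3 .
\end{equation*}
In other words, $L\subset C+\frac{2t}3P_\Theta$. By Maurey's lemma again, $C$ is covered by $(2M)^{m^2}$ translates of $\frac t3L\subset\frac t3P_\Theta$. Hence $L$ is covered by at most
\begin{equation*}
(2M)^{m^2}\leq\e^{2\epsilon nm^2}\leq\e^{n/4}\leq(4/3)^n
\end{equation*}
translates of $tP_\Theta$. Since $L$ and $P_\Theta$ are convex and symmetric, the Brunn--Minkowski inequality shows that $\vol(L\cap(z+tP_\Theta))$ is largest for $z=0$. Therefore $\vol(L\cap tP_\Theta)\geq(3/4)^n\vol(L)$, and
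\begin{equation*}
\vol(P_\Theta\cap\epsilon^{-1}K)\geq\vol(P_\Theta\cap t^{-1}L)\geq(3b)^n\vol(L)\geq3^n\vol(K).
\end{equation*}
We conclude with Theorem \ref{Theorem 1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 2}]
If $E$ has nontrivial type, then so has $E^*$ (see \cite{Pis82}). Type passes to subspaces and to quotients, so $X$ and $X^*$ have type $p$ with constant $\tau$, for some $p>1$ and $\tau$ depending only on $E$. We apply Proposition \ref{prop-type} with $L=K$.

If $E$ has cotype $2$, a theorem of Bourgain and Milman \cite{BM} states that $K$ contains a centered ellipsoid $L$ with $\vol(K)\leq b^n\vol(L)$, where $b$ depends only on $E$. Proposition \ref{prop-type} applies again, with $p=2$ and $\tau=1$. In both cases, the bound on $\chi_m(X)$ follows from \eqref{chi}.
\end{proof}

The spaces $L_p$ and $S_p$ have nontrivial type for $1<p<\infty$ and cotype $2$ for $p=1$; for the Schatten classes, see \cite{TJ}. So, for instance, the Schatten $p$-norm on $d\times d$ matrices has $\log(1/m_1)$ of order $d^2$ for every fixed $p<\infty$.

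\begin{remark}
Proposition \ref{prop-type} applies to every norm within a bounded factor of one of these, and so to sets of norms with nonempty interior. In view of \cite{ABD}, a typical norm in such a set has an ordinary chromatic number that is at most linear in $n$, whereas its measurable chromatic number is exponential. For the Euclidean norm in dimension at least $4$, the two numbers are equal \cite{Dav}.
\end{remark}

\section{Hypersurfaces that are not convex}\label{section-star}

We stated Theorem \ref{theorem-general} for gauges in order to cover the following situation, where the Euclidean sphere is replaced by an arbitrary symmetric Lipschitz graph over it. Here $|\cdot|$ is the Euclidean norm.

\begin{theorem}\label{Theorem star}
There is an absolute constant $c>0$ such that, if a gauge $N$ satisfies $N(x)\geq|x|$ and $|N(x)-N(y)|\leq b|x-y|$ for all $x,y\in\R^n$, then
\begin{equation*}
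m_1(N)\leq\e^{-cn/b^{10}}.
\end{equation*}
\end{theorem}

\begin{proof}
We have $b\geq1$, and by \eqref{half} we may assume that $n\geq512b^2$. Since $m_1(N)=m_1(N/b)$, we apply Theorem \ref{theorem-general} to the gauge $N/b$ and the Euclidean norm, with $q=1/(48b)$. Let $W=(\zeta-\zeta')/2$, where $\zeta$ and $\zeta'$ are independent and uniform on the Euclidean unit sphere.

The event in \eqref{caps} implies that $|W|<1/4$ or $|\theta(W)|>1/(8b)$. So it implies that $\zeta\cdot\zeta'>7/8$, or that one of $|\theta(\zeta)|$ and $|\theta(\zeta')|$ exceeds $1/(8b)$. A spherical cap $\{\zeta:\zeta\cdot z\geq s\}$, with $|z|=1$ and $s\geq0$, has measure at most $\e^{-ns^2/2}$ (see \cite{Ball}). Hence our event has probability at most $5\e^{-n/(128b^2)}\leq\e^{-k}$, where $k=n/(256b^2)$.
\end{proof}

\section{Open problems}

The following questions are left open by this work.

\begin{enumerate}
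\item Is there an absolute constant $c>0$ such that $m_1(X)\leq\e^{-cn}$ for every norm on $\R^n$? By Theorem \ref{Theorem 1}, only the unit balls that are close in volume to a polyhedron with $\e^{o(n)}$ facets remain. Flat facets can support sharp edges, so Lemma \ref{lemma-gradient} would have to be replaced by an estimate that allows a few exceptional directions at each point.

\item Does Theorem \ref{Theorem 2} hold for every Banach space of finite cotype?

\item Is $m_1(X)\leq2^{-n}$ for every norm? This would contain the conjecture of Bachoc and Robins. If $S$ avoids $1$ in $X$, then $S^j$ avoids $1$ for the norm with unit ball $K^j$. So a bound $(2+o(1))^{-n}$, valid for all norms, would already imply the exact inequality in every dimension.
\end{enumerate}

\end{document}
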